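\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=27mm]{geometry}
\newcommand{\leqs}{\leqslant}
\newcommand{\geqs}{\geqslant}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\renewcommand{\l}{\lambda}
\newcommand{\e}{\epsilon}
\newcommand{\s}{\sigma}
\newcommand{\C}{\mathcal{C}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cE}{\mathcal{E}}
\newtheorem{theorem}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{remk}{Remark}
\newtheorem{defn}[thm]{Definition}

\begin{document}

\title[Maximal subgroups in almost all dimensions]{The maximal subgroups of the finite classical groups in almost all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a finite almost simple classical group over $\mathbb{F}_q$ whose natural module has dimension $n$. The geometric maximal subgroups of $G$ are known, but those in Aschbacher's collection $\cS$ have been classified only for $n \leqs 17$. We determine $\cS$, for every $q$ and every type of classical group, when $n$ lies outside a fixed set containing $O(x^{5/6+\delta})$ integers up to $x$. This gives a complete description of the maximal subgroups in almost all dimensions. The main tool is a new bound in modular representation growth: a simple algebraic group with Coxeter number $h$ has $O(x^{2/h+\delta})$ restricted irreducible modules of dimension at most $x$, uniformly in the rank and the characteristic. We also show that in every dimension the socles of the subgroups in $\cS$ form $O(n)$ classes under automorphisms, which is best possible.
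\end{abstract}

\maketitle

\section{Introduction}\label{s:intro}

Let $G$ be an almost simple group whose socle $G_0$ is a classical group over $\mathbb{F}_q$, where $q=p^f$ and $p$ is prime. Let $V$ be the natural module and put $n=\dim V$. By Aschbacher's theorem \cite{asch}, a core-free maximal subgroup of $G$ lies in one of the geometric collections $\C_1,\ldots,\C_8$, or in a collection $\cS$ of almost simple subgroups acting absolutely irreducibly on $V$. For $n \geqs 13$, Kleidman and Liebeck \cite{KL} decide exactly which geometric subgroups are maximal. So $\cS$ is the only missing part of the picture.

The members of $\cS$ have been listed for $n\leqs 12$ by Bray, Holt and Roney-Dougal \cite{BHR}, and for $13 \leqs n\leqs 17$ by Schr\"oder \cite{Schroder} and Rogers \cite{Rogers}. These classifications begin with a list of all the irreducible $n$-dimensional modules for quasisimple groups, and no such list is available for general $n$. Applications have therefore relied on bounds. Liebeck \cite{L85} found the subgroups in $\cS$ of large order, and his theorem was sharpened by Burness, Guralnick and Saxl \cite{BGS}. Recently, Burness and Wang \cite{BW} listed those of order at least $q^n$, a result which is used in work on Kantor's conjecture for generalised quadrangles \cite{BFL}.

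Our aim is to determine $\cS$ itself for almost all $n$. The model is the theorem of Cameron, Neumann and Teague \cite{CNT} that for almost all $n$, the only primitive groups of degree $n$ are $A_n$ and $S_n$. In characteristic zero, Liebeck and Shalev \cite{LSh} proved the corresponding sparsity theorem for the degrees of quasisimple groups. Two further difficulties arise over finite fields. There is no formula for the dimensions of the irreducible modules, and a statement valid for all $q$ has to take account of all characteristics at once.

\begin{theorem}\label{t:main}
There is a set $\cE$ of positive integers, with
\[
|\cE\cap[1,x]| = O_\delta(x^{5/6+\delta}) \quad \mbox{for all $\delta>0$},
\]
which has the following property. Let $G$ be an almost simple classical group over any finite field $\mathbb{F}_q$, with socle $G_0$ and natural module $V$ of dimension $n\not\in\cE$. Then a subgroup $H$ of $G$ is a maximal subgroup in $\cS$ if and only if
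\[
H=N_G(H_0) \quad\mbox{and}\quad G=G_0H,
\]
where $(H_0,V)$ is in Table \ref{tab:main} and $G_0$ is the classical group attached to $(H_0,V)$.
\end{theorem}

\begin{table}[h]
\[
\begin{array}{llll}\hline
 & H_0 & V & \mbox{Conditions}\\ \hline
{\rm (a)} & A_{n+2} & \mbox{fully deleted} & p \mid n+2\\
 & A_{n+1} & \mbox{fully deleted} & p\nmid n+1; \mbox{ if $p\mid n+2$ then $p=2$ and $4\mid n$}\\[1mm]
{\rm (b)} & {\rm L}_2(q) & L((n-1)\l_1) & n\leqs p,\ n<q\\[1mm]
{\rm (c)} & {\rm L}_3^{\e}(q) & L((a+c-1)\l_1+(b+c-1)\l_2) & a,b,c\geqs 1,\ a\ne b,\ a+b+c=p,\\
 & & & n=c\left(ab+p(p+c)/2\right)\\[1mm]
{\rm (d)} & {\rm L}_2(t) & \mbox{any irreducible module} & \mbox{$t\ne p$ prime, } n\in\{t\pm1,(t\pm1)/2\},\\
 & & & \mbox{$V$ not fully deleted}\\ \hline
\end{array}
\]
\caption{The collection $\cS$ for $n\not\in\cE$}\label{tab:main}
\end{table}

\begin{remk}\label{r:main}
We make several comments on Theorem \ref{t:main}.
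\begin{itemize}
\item[(i)] In Table \ref{tab:main}, ``fully deleted'' refers to the fully deleted permutation module \cite[Section 5.3]{KL}, taken in row (d) for the action on $t+1$ points. In row (a) we have $q=p$ and $G_0$ is orthogonal or ${\rm Sp}_n(2)$. In row (b), $G_0$ is ${\rm PSp}_n(q)$ or $\Omega_n(q)$, according as $n$ is even or odd. In row (c), $G_0={\rm L}_n^{\e}(q)$.
\item[(ii)] Together with the Main Theorem of \cite{KL}, this describes all the core-free maximal subgroups of $G$ when $n\not\in\cE$. The set $\cE$ does not depend on $q$, and it is thin enough for the theorem to apply to almost all prime dimensions too.
\item[(iii)] Row (d) occurs for only $O(x/\log x)$ values of $n\leqs x$, and for fixed $p$ rows (b) and (c) occur for only finitely many $n$. So in a fixed characteristic, and for almost all $n$, every member of $\cS$ is an alternating or symmetric group on its fully deleted permutation module.
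\item[(iv)] The set $\cE$ is defined in terms of unknown module dimensions, and we bound its size without computing it. So the theorem does not settle any prescribed value of $n$. We do not claim that the exponent $5/6$ is optimal.
\end{itemize}
\end{remk}

The main difficulty comes from groups of Lie type in the defining characteristic. For a simply connected simple algebraic group $X$ in characteristic $p$, let $R(X,x)$ be the number of $p$-restricted irreducible modules of dimension at most $x$. Guralnick, Larsen and Tiep \cite{GLT} proved that $R(X,x)\leqs x^{3.8}$. This cannot give a density theorem, which needs an exponent below $1$. In characteristic zero, Larsen and Lubotzky \cite{LL} showed that the correct exponent is $2/h$, where $h$ is the Coxeter number. We show that it is valid in every characteristic.

\begin{theorem}\label{t:growth}
For each $\delta>0$ there is a constant $C$ such that
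\[
R(X,x)\leqs C x^{2/h+\delta}
\]
for all $x \geqs 1$ and all simply connected simple algebraic groups $X$ in positive characteristic.
\end{theorem}

On letting $p\to\infty$ and applying \cite{LL}, we see that $2/h$ cannot be decreased for any root system.

Our last result holds in every dimension. In \cite{GLT}, the number of classes of subgroups in $\cS$ is bounded by a polynomial in $n$, and H\"as\"a \cite{Hasa} obtained the bound $O(n^{5.2})$.

\begin{theorem}\label{t:count}
Let $G$ be an almost simple classical group of dimension $n$.
\begin{itemize}
\item[{\rm (i)}] The socles of the subgroups in $\cS$ lie in $O(n)$ classes under ${\rm Aut}(G_0)$. For infinitely many $n$, there is a group $G$ with at least $n/5$ such classes.
\item[{\rm (ii)}] The collection $\cS$ consists of $O_\delta(n^{11/6+\delta})$ conjugacy classes of $G$.
\end{itemize}
\end{theorem}

We divide the analysis according to whether the socle $H_0$ of a subgroup in $\cS$ belongs to ${\rm Lie}(p)$, the set of simple groups of Lie type in characteristic $p$. The case $H_0\not\in{\rm Lie}(p)$ is treated in Section \ref{s:notlie}, using known gap theorems and a count of Brauer characters.

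Theorem \ref{t:growth} is proved in Section \ref{s:growth}. The key step is Proposition \ref{p:lower}, a substitute for Weyl's dimension formula in which each factor $\la\l+\rho,\alpha^\vee\ra$ is replaced by its distance from $p\mathbb{Z}$. To prove it, we evaluate Lusztig's character formula at an element where all of its terms have the same sign. A covering by Levi subgroups then makes the resulting estimate uniform in the rank.

In Section \ref{s:liep} we sum over all characteristics, which handles $H_0\in{\rm Lie}(p)$. In Section \ref{s:final} we show that the surviving subgroups are maximal and complete the proofs.

\medskip

\noindent\textbf{Notation.} Simple groups are named as in \cite{KL}, and fundamental weights $\l_i$ are numbered as in Bourbaki. We write $L(\l)$ for the irreducible module of highest weight $\l$. The expressions $A\ll B$ and $A=O(B)$ have the same meaning. Implied constants may depend on an arbitrarily small $\delta>0$, and on any root system that has been fixed. They never depend on the characteristic.

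\section{The collection $\cS$}\label{s:prel}

Bounded values of $n$ do not affect Theorems \ref{t:main} and \ref{t:count}, so we assume $n\geqs 13$. We follow the definition in \cite[p.3]{KL}.

\begin{defn}\label{d:s}
Let $H_0$ be a nonabelian simple group and let $V$ be a nontrivial absolutely irreducible module in characteristic $p$ for its full covering group $L$, written over the smallest possible field. The classical group \emph{attached} to $(H_0,V)$ is the simple classical group on $V$ which is
\begin{itemize}
\item orthogonal if $L$ preserves a nondegenerate quadratic form;
\item symplectic if $L$ preserves a nondegenerate alternating form, but no such quadratic form;
\item unitary if $L$ preserves a nondegenerate hermitian form;
\item linear otherwise.
\end{itemize}
A core-free maximal subgroup $H$ of $G$ is in $\cS$ if it is almost simple with socle $H_0\not\cong G_0$, and $G_0$ is attached to $(H_0,V)$.
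\end{defn}

If $H\in\cS$, then $H=N_G(H_0)$ and $G=G_0H$. By \cite[Corollary 2.10.4]{KL}, the module $V$ determines $H_0\leqs G_0$ up to conjugacy in the projective similarity group. It therefore gives at most $n$ classes in $G_0$ if $G_0$ is linear or unitary, and at most $8$ otherwise.

Let $K$ be the algebraic closure of $\mathbb{F}_p$ and put $\bar V=V\otimes K$. Suppose $H_0\in{\rm Lie}(p)$. By Steinberg's tensor product theorem,
\begin{equation}\label{e:st}
\bar V=V_1\otimes\cdots\otimes V_m,
\end{equation}
where the $V_i$ are distinct Frobenius twists of nontrivial restricted modules. For types $B_2$ and $F_4$ with $p=2$, and $G_2$ with $p=3$, we use Steinberg's finer factorisation, which separates long and short simple roots. The factors in \eqref{e:st} are unique, and the set of possible factors is preserved by field twists, duality and automorphisms of $L$.

Let $\mathcal{A}$ be the group of abstract automorphisms of ${\rm PGL}(\bar V)$ generated by the inner automorphisms, the Frobenius map and the inverse-transpose map. Let $Y$ be the image of ${\rm SL}(\bar V)$, ${\rm Sp}(\bar V)$ or ${\rm SO}(\bar V)$, as appropriate. Then $G_0=(Y_\s)'$ for some $\s\in\mathcal{A}$, and $G$ is induced by elements of $\mathcal{A}$ commuting with $\s$. The next lemma is well known in stronger forms (see \cite{Seitz,Schaffer}), but we include the short proof.

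\begin{lem}\label{l:tensor}
If $H\in\cS$ and $H_0\in{\rm Lie}(p)$, then $\s$ permutes the factors in \eqref{e:st} transitively. In particular, $V$ is determined by $\s$ and $V_1$, and $n=(\dim V_1)^m$.
\end{lem}

\begin{proof}
Assume $m\geqs2$. Let $H_i\cong H_0$ be the image of $L$ in ${\rm PGL}(V_i)$ and put $E=H_1\times\cdots\times H_m$, so that $H_0$ is a diagonal subgroup of $E$. By the uniqueness of the factors and Schur's lemma, each element of $\mathcal{A}$ normalising $H_0$ permutes the $H_i$.

If $V$ is self-dual, then so is each $V_i$, and $E$ preserves the bilinear form on $\bar V$. When $p=2$, it also preserves the associated quadratic form which vanishes on the pure tensors. Hence $E\leqs Y$.

Since $\s$ centralises $H_0$, we have $E_\s\cong H_0^{\,j}$, where $j$ is the number of orbits of $\s$ on the factors. This is a subgroup of $G_0$ normalised by $H$. If $j>1$, then $H<HE_\s<G$, contrary to maximality.
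\end{proof}

\begin{defn}
A family of absolutely irreducible modules, for varying groups and in varying characteristics, is \emph{sparse} if both of the following hold for every $\delta>0$.
\begin{itemize}
\item[(S1)] The number of integers up to $x$ which occur as the dimension of a member is $O(x^{5/6+\delta})$.
\item[(S2)] In any one characteristic, the number of members of dimension $n$ is $O(n^{5/6+\delta})$.
\end{itemize}
\end{defn}

\section{Proof of Theorem \ref{t:main}: $H_0\not\in{\rm Lie}(p)$}\label{s:notlie}

\begin{thm}\label{t:nondef}
Consider the nontrivial irreducible $KL$-modules, where $p$ is any prime and $L$ is the full covering group of a simple group not in ${\rm Lie}(p)$. Omit the fully deleted permutation modules for alternating groups and all modules for ${\rm SL}_2(t)$. Then the remaining family is sparse.
\end{thm}

If $p\nmid|L|$, then the Brauer degrees of $L$ are its ordinary degrees. So any finite set of groups contributes only finitely many dimensions, and we may ignore the sporadic groups and the exceptional Schur multipliers. The theorem thus follows from the next two propositions.

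\begin{prop}\label{p:alt}
Theorem \ref{t:nondef} holds for the alternating groups.
\end{prop}

\begin{proof}
Let $V$ be a module in the family for $2.A_d$, with $d$ large and $\dim V\leqs x$. Results of James \cite{James} and Wagner \cite{Wagner} give $\dim V\geqs d(d-5)/4$, so $d\ll x^{1/2}$.

Suppose $V$ is faithful for $2.A_d$. Then $\dim V\geqs 2^{(d-\log_2 d-4)/2}$ by \cite{Wagner}, so $d\ll\log x$. The group has $e^{O(\sqrt d)}\ll x^{\delta}$ conjugacy classes and its order has at most $d$ prime divisors. So these modules contribute $O(x^{2\delta})$ in (S1) and (S2).

Now suppose $V$ is a constituent of the restriction to $A_d$ of an irreducible $KS_d$-module $D^\mu$, so $\dim D^\mu$ is $\dim V$ or $2\dim V$. By \cite[Theorem 5.1]{GLT}, after tensoring with the sign module if necessary, we have
\[
\dim D^\mu\geqs 2^{j/2},\quad\mbox{where } j=d-\mu_1.
\]
Hence $j\ll\log x$, which leaves $e^{O(\sqrt{\log x})}\ll x^\delta$ partitions $\mu$ for each $d$. This proves (S2).

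For (S1), fix $d$ and $\mu$. By the James--Murphy formula \cite{JM}, $D^\mu$ is the full Specht module unless $p$ divides the hook length of a node in a column of length at least two. There are at most $2j$ such nodes, each with hook length at most $d$. So $\dim D^\mu$ takes $O(j\log d)$ values as $p$ varies, and we obtain $O(x^{1/2+2\delta})$ dimensions in all.
\end{proof}

\begin{prop}\label{p:cross}
Theorem \ref{t:nondef} holds for the groups of Lie type.
\end{prop}

\begin{proof}
Write $L=X^F$, where $X$ is simply connected of rank $r\geqs2$ and $L$ is defined over $\mathbb{F}_t$ with $p\nmid t$. If $L$ has a nontrivial module of dimension at most $x$, then $r\log t\ll\log x$ by the Landazuri--Seitz bounds \cite{LaSe}. So $|L|$ has $O((\log x)^2)$ prime divisors. In (S1), it therefore suffices to bound the number of dimensions for each $L$ uniformly in $p$, and then to sum over $L$.

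\medskip

\noindent\emph{Case 1. Suzuki and Ree groups.}

The groups ${}^2B_2(t)$, ${}^2G_2(t)$ and ${}^2F_4(t)$ have $O(t)$, $O(t)$ and $O(t^2)$ classes. Their nontrivial modules have dimension $\gg t^{3/2}$, $t^2$ and $t^5$, respectively \cite{LaSe}. Since $t$ is a power of $2$ or $3$, there are $O(x^{2/3})$ modules to count.

\medskip

From now on we exclude these groups. Then a nontrivial irreducible $KL$-module is either a Weil module for ${\rm SL}^{\pm}_{r+1}(t)$ or ${\rm Sp}_{2r}(t)$ (the latter with $t$ odd), or it satisfies
\begin{equation}\label{e:gap}
\dim V\gg t^{\max\{r+1,\,2r-3\}}
\end{equation}
with an absolute implied constant. This is a weak form of the gap theorems in \cite{GT,HM,GMST} for the groups with Weil modules, and it follows from \cite{LaSe} for the others.

\medskip

\noindent\emph{Case 2. Weil modules.}

Each group has $O(t)$ Weil modules. Their dimensions are within a bounded distance of $(t^{r+1}-1)/(t-1)$, $t^{r+1}/(t+1)$ or $t^r/2$, according to the type of $L$. Since $r\geqs2$, this gives $O(x^{1/2})$ dimensions up to $x$. Given $n$ and $r$, there are $O(1)$ possibilities for $t$, and $t\ll n^{1/2}$. So (S2) holds as well.

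\medskip

\noindent\emph{Case 3. Other modules, $r\geqs6$.}

By \cite[Theorem 1.1]{FG}, $L$ has $O(t^r)$ conjugacy classes. Summing over the $t$ permitted by \eqref{e:gap}, we get $O(x^{(r+1)/(2r-3)})\ll x^{7/9}$ modules for each of the $O(\log x)$ values of $r$.

\medskip

\noindent\emph{Case 4. Other modules, $2\leqs r\leqs5$.}

Let $X^*$ be the dual group and $W$ the Weyl group. Call a semisimple element of $X$ or $X^*$ \emph{generic} if its centraliser is a maximal torus. By \cite{BM,BR}, each class of generic $p'$-elements in $X^{*F}$ labels a different $p$-block of $L$. This block has a unique irreducible module, whose dimension is the part of $|L:T^F|$ prime to $t$, where $T$ is the corresponding torus of $X$. We call these modules generic.

We claim that only $O(t^{r-1})$ irreducible $KL$-modules are not generic. In each $F$-stable maximal torus of $X$ or $X^*$, all but $O(t^{r-1})$ of the $F$-fixed elements are generic. Dual tori have the same number of fixed points. So in both $L$ and $X^{*F}$, the number of classes of generic $p'$-elements is
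\[
\frac1{|W|}\sum_{w\in W}|T_w^F|_{p'}+O(t^{r-1}).
\]
Moreover, $L$ has $O(t^{r-1})$ non-generic semisimple classes, and the centraliser of each has $O(1)$ unipotent classes. Thus the number of $p$-regular classes of $L$ exceeds the number of generic modules by $O(t^{r-1})$, as claimed.

By \eqref{e:gap} we have $t\ll x^{1/(r+1)}$, so the non-generic modules number $O(x^{r/(r+1)})\ll x^{5/6}$ in total. The dimensions of the generic modules are given by boundedly many nonconstant polynomials in $t$, which proves (S1). A given dimension $n$ then allows $O(1)$ values of $t$, each with $O(t^r)\ll n^{5/6}$ generic modules. This proves (S2).
\end{proof}

\section{Proof of Theorem \ref{t:growth}}\label{s:growth}

Let $X$ be a simply connected simple algebraic group over $K$, with root system $\Phi$ of rank $r$, Weyl group $W$ and Coxeter number $h$. Let $\rho$ and $\rho^\vee$ be the half-sums of the positive roots and coroots, and let $\chi(\l)$ denote the Weyl character. For an integer $m$, let $\|m\|$ be the distance from $m$ to $p\mathbb{Z}$. Set
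\[
\Pi(\l)=\prod_{\alpha>0}\bigl(1+\|\la\l+\rho,\alpha^\vee\ra\|\bigr).
\]

\begin{prop}\label{p:lower}
Fix $\Phi$. Then $\dim L(\l)\gg\Pi(\l)$ for all primes $p$ and all $p$-restricted weights $\l$.
\end{prop}

\begin{proof}
If $p$ is bounded then so is $\Pi(\l)$, so we may assume that $p$ is large in terms of $\Phi$.

First suppose $\l$ is $p$-regular. Write $\l=w\cdot\mu$, where $\mu$ is in the lowest alcove and $w$ is in the affine Weyl group $W_p=W\ltimes p\mathbb{Z}\Phi$. For large $p$, Lusztig's character formula holds for restricted weights (see \cite{AJS} and \cite[II.8.22]{Jan}). It states that
\begin{equation}\label{e:lcf}
{\rm ch}\,L(\l)=\sum_{y}{\rm sgn}(w)\,{\rm sgn}(y)\,m_y\,\chi(y\cdot\mu),
\end{equation}
summed over the $y\in W_p$ with $y\cdot\mu$ dominant, where $m_y$ is the value at $1$ of a Kazhdan--Lusztig polynomial. In particular, $m_w=1$, and $m_y\geqs0$ for all $y$ by \cite{KaLu}.

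Let $\omega$ be the specialisation of formal characters given by $e^\nu\mapsto\exp(2\pi i\la\nu,\rho^\vee\ra/p)$. This is the usual quantum dimension (compare \cite{AP}). By Weyl's denominator identity for the dual root system,
\[
S(\nu):=\sum_{z\in W}{\rm sgn}(z)\,\omega(e^{z\nu})=\prod_{\alpha>0}2i\sin\bigl(\pi\la\nu,\alpha^\vee\ra/p\bigr).
\]
Since $p\geqs h$, we have $S(\rho)\ne0$, and so $\omega(\chi(\nu))=S(\nu+\rho)/S(\rho)$. As $\la\beta,\rho^\vee\ra$ is an integer for all $\beta\in\mathbb{Z}\Phi$, we have $S(y\nu)={\rm sgn}(y)S(\nu)$ for all $y\in W_p$. Hence the signs in \eqref{e:lcf} cancel and
\[
\omega({\rm ch}\,L(\l))=\Bigl(\sum_y m_y\Bigr)\frac{S(\l+\rho)}{S(\rho)}.
\]
The left hand side is a sum of $\dim L(\l)$ roots of unity. Therefore
\[
\dim L(\l)\geqs\prod_{\alpha>0}\frac{|\sin(\pi\la\l+\rho,\alpha^\vee\ra/p)|}{\sin(\pi\la\rho,\alpha^\vee\ra/p)}
\geqs\prod_{\alpha>0}\frac{2\|\la\l+\rho,\alpha^\vee\ra\|}{\pi\la\rho,\alpha^\vee\ra}\gg\Pi(\l).
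\]

Now let $\l$ be arbitrary. It lies in the upper closure of a unique alcove, and the weights in this alcove are restricted. Up to translation, the alcoves are the $p$-fold dilates of finitely many fixed simplices. So this alcove contains a weight $\l'$ at bounded distance from $\l$.

Translation from $\l'$ to $\l$ sends $L(\l')$ to $L(\l)$ \cite[II.7.15]{Jan}. By adjunction, $L(\l')$ embeds in $L(\l)\otimes L(\nu)$, where $\nu$ is the dominant conjugate of $\l'-\l$. Since $\dim L(\nu)$ is bounded,
\[
\dim L(\l)\gg\dim L(\l')\gg\Pi(\l')\gg\Pi(\l).\qedhere
\]
\end{proof}

Let $\zeta_X(s)=\sum_\l(\dim L(\l))^{-s}$, summed over the restricted weights. Note that
\begin{equation}\label{e:rz}
R(X,x)\leqs\zeta_X(s)\,x^s\quad\mbox{for all $s>0$}.
\end{equation}

\begin{prop}\label{p:zeta}
Fix $\Phi$ and $s>2/h$. Then $\zeta_X(s)$ is bounded independently of $p$.
\end{prop}

\begin{proof}
We may assume $p$ is large. Given $\l$, choose positive coroots $\beta_1,\ldots,\beta_r$ in turn, taking $\beta_i$ outside the span of its predecessors with $y_i=\|\la\l+\rho,\beta_i\ra\|$ minimal. Then $y_1\leqs\cdots\leqs y_r$.

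Let $N_i$ be the number of positive coroots in the span of $\beta_1,\ldots,\beta_i$, and put $N_0=0$. These are the positive elements of a parabolic subsystem of rank $i$, whose components have Coxeter number at most $h$. So $N_i\leqs ih/2$, with equality for $i=r$. By partial summation,
\[
\Pi(\l)\geqs\prod_{i=1}^r(1+y_i)^{N_i-N_{i-1}}\geqs\prod_{i=1}^r(1+y_i)^{h/2}.
\]

The $\beta_i$ span a sublattice of bounded index in the coroot lattice. Since $p$ is large, a restricted weight $\l$ is determined by the $\beta_i$ and the residues of the $\la\l+\rho,\beta_i\ra$ modulo $p$. Proposition \ref{p:lower} now gives
\[
\zeta_X(s)\ll|\Phi|^r\Bigl(\sum_{m\in\mathbb{Z}}(1+|m|)^{-sh/2}\Bigr)^{r}<\infty.\qedhere
\]
\end{proof}

\begin{prop}\label{p:rank}
Fix $k\geqs5$. Then $\zeta_X(9/k)$ is bounded over all $p$ and all $X$ of rank $r>2k$.
\end{prop}

\begin{proof}
Here $X$ is classical, and the nodes $1,\ldots,r-1$ of its Dynkin diagram form a diagram of type $A_{r-1}$. Put $s=3/k$ and $u=\lfloor(r-1)/k\rfloor-1$. Consider the two subdiagrams obtained by deleting
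\[
\{k,2k,\ldots,uk\}\quad\mbox{and}\quad\{k+1,2k+1,\ldots,uk+1\},
\]
and call their connected components \emph{blocks}. Each node lies in one or two blocks. Each block has rank at most $2k$ and Coxeter number at least $k$. By Proposition \ref{p:zeta}, there is a constant $A\geqs1$, depending only on $k$, which bounds the value of $\zeta(s)$ for every block.

For a block $B$, let $d_B(\l)$ be the dimension of the irreducible module for $B$ whose highest weight is the restriction of $\l$. By Smith's theorem \cite{Smith}, $\dim L(\l)$ is at least the product of the $d_B(\l)$ over the blocks of either subdiagram. It is also at least $|W\l|$. Hence
\[
(\dim L(\l))^3\geqs|W\l|\prod_B d_B(\l).
\]
Let $J$ be the support of $\l$. The number $o(J)=|W\l|$ depends only on $J$, and $\l$ is determined by its restrictions to the blocks meeting $J$. There are at most $2|J|$ such blocks, so
\begin{equation}\label{e:supp}
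\zeta_X(3s)\leqs\sum_J A^{2|J|}o(J)^{-s}.
\end{equation}

Put $J'=J\setminus\{r\}$ and $j=|J'|$. Let $m$ be the maximum of $\min\{i,r-i\}$ over $i\in J'$, with $m=0$ if $J'$ is empty. The orbit of $\l$ under $W(A_{r-1})$ has length a multinomial coefficient with $j+1$ parts. This is at least $j!$, and it is at least $\binom ri$ for each $i\in J'$. So $o(J)\geqs\max\{j!,2^m\}$. Given $j$ and $m$, there are at most $\binom{2m}{j}$ choices for $J'$. Therefore the sum in \eqref{e:supp} is at most
\[
2A^2\sum_{m\geqs0}2^{-ms/2}\sum_{j\geqs0}\binom{2m}{j}A^{2j}(j!)^{-s/2}.
\]
Choose $\eta>0$ with $(1+\eta)^2<2^{s/2}$. Since $A^{2j}(j!)^{-s/2}\ll\eta^j$, the inner sum is $O((1+\eta)^{2m})$. So the series converges, and its value depends only on $k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:growth}]
Choose $k\geqs5$ with $9/k<\delta$. In view of \eqref{e:rz}, the result follows from Proposition \ref{p:rank} if $r>2k$. For the finitely many remaining root systems, it follows from Proposition \ref{p:zeta}.
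\end{proof}

\section{Proof of Theorem \ref{t:main}: $H_0\in{\rm Lie}(p)$}\label{s:liep}

We keep the notation of Section \ref{s:growth}. If $X$ is classical, then we call $L(\l_1)$ and its dual \emph{natural}.

\begin{thm}\label{t:def}
Consider the nontrivial, non-natural restricted irreducible modules for the groups $X$ of rank at least $2$, in all positive characteristics. Omit those in row {\rm (c)} of Table \ref{tab:main}. Then the remaining family is sparse.
\end{thm}

Theorem \ref{t:growth} controls a single characteristic. To sum over $p$, we need to know how many characteristics can behave differently from characteristic zero.

\begin{lem}\label{l:primes}
Let $\l$ be restricted with $\dim L(\l)\leqs x$, where $x\geqs2$. Then either $L(\l)$ is the Weyl module, or
\[
p\ll h+x^{1/r'}\log x,\quad\mbox{where } r'=\min\{r,4\}.
\]
The implied constant is absolute.
\end{lem}

\begin{proof}
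We may assume $p\geqs5$. Let $a$ be the largest coefficient of $\l$. Take a connected subdiagram of rank $r'$ containing the corresponding node. By Premet's theorem \cite{Premet}, the associated irreducible module for this subdiagram has the same set of weights as its Weyl module. The convex hull of these weights contains a ball of radius $\gg a$. So $x\gg a^{r'}$ by \cite{Smith}.

If $J$ is the support of $\l$, then $x\geqs|W\l|\geqs2^{|J|}$. Hence
\[
\la\l+\rho,\alpha^\vee\ra\leqs h+6a|J|\ll h+x^{1/r'}\log x
\]
for all $\alpha>0$. If $p$ is at least each of these numbers, then $\l$ is in the closure of the lowest alcove and the Weyl module is irreducible \cite[II.5.6]{Jan}.
\end{proof}

For a given root system and a given $x$, every Weyl dimension up to $x$ is the dimension of a restricted irreducible module in any one sufficiently large characteristic. So in (S1) we need only consider the primes permitted by Lemma \ref{l:primes}, and one more.

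\begin{proof}[Proof of Theorem \ref{t:def}]
For $r\geqs12$ we use \cite[Theorem 5.1]{Lubeck}. This shows that the nontrivial restricted modules of dimension at most $r^3/8$ have $O(1)$ possible dimensions for each $r$, independently of $p$. It also shows that the non-natural ones have dimension at least $r^2/2$. Note that $h\geqs13$ here.

In a fixed characteristic, Theorem \ref{t:growth} now bounds the number of nontrivial, non-natural modules of dimension at most $x$, over all types of rank at least $2$, by
\begin{equation}\label{e:fixedp}
O(x^{2/3+\delta})+O(x^{1/2}\cdot x^{2/13+\delta})\ll x^{2/3+\delta}.
\end{equation}
This proves (S2). For (S1) we consider four cases.

\medskip

\noindent\emph{Case 1. $r\geqs12$.}

The modules of dimension at most $r^3/8$ give $O(x^{1/2})$ dimensions. For the others we have $r\ll x^{1/3}$, and so Lemma \ref{l:primes} leaves $O(x^{1/3})$ primes for each $r$. By Theorem \ref{t:growth}, the total is $O(x^{2/3+2/13+\delta})$, and $2/3+2/13<5/6$.

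\medskip

\noindent\emph{Case 2. $3\leqs r\leqs11$, or type $G_2$.}

By Lemma \ref{l:primes} and Theorem \ref{t:growth}, there are $O(x^{1/r'+2/h+\delta})$ dimensions. For $G_2$ the exponent $1/r'+2/h$ is $1/2+1/3$. In the other cases it is at most $1/3+1/2$.

\medskip

\noindent\emph{Case 3. Type $C_2$.}

We may assume $p\geqs5$. Write $\l+\rho=(u,v)$ in the standard orthonormal basis, and set $y=u-v$ and $z=u+v$. Then $1\leqs y,v\leqs p$ and the Weyl dimension is
\[
\Delta(\l)=\tfrac16uv(u^2-v^2)=\tfrac1{24}yz(z^2-y^2).
\]
If $z\leqs p$, then $\dim L(\l)=\Delta(\l)$, and this gives $O(x^{1/2+\delta})$ dimensions.

The other restricted weights lie in the upper closures of three alcoves, listed below. For $\l$ inside one of these alcoves, the Weyl module has two composition factors $L(\l)$ and $L(\l')$, where $\l'$ is the reflection of $\l$ in the indicated wall \cite{Jan77}. By translation, $\dim L(\l)\geqs\Delta(\l)-\Delta(\l')$ throughout the upper closure. We compute:
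\[
\begin{array}{llll}\hline
\mbox{Region} & \mbox{Wall} & (i,j) & \Delta(\l)-\Delta(\l')\\ \hline
z>p,\ u\leqs p & z=p & (y,\,z-p) & ij(3p^2+j^2-i^2)/12\\
u>p,\ z\leqs2p & u=p & (v,\,u-p) & ij(3p^2+j^2-i^2)/3\\
z>2p & z=2p & (y,\,z-2p) & ij(12p^2+j^2-i^2)/12\\ \hline
\end{array}
\]
In each region the pair $(i,j)$ determines $\l$. Moreover, $1\leqs i,j\leqs p$, and so $\dim L(\l)\geqs ijp^2/6$. The number of pairs $(p,\l)$ with $\dim L(\l)\leqs x$ is therefore
\[
\ll\sum_{p}\min\{p^2,\,xp^{-2}\log x\}\ll x^{3/4}\log x.
\]

\medskip

\noindent\emph{Case 4. Type $A_2$.}

Write $\l+\rho=u\l_1+v\l_2$ with $1\leqs u,v\leqs p$. The Weyl dimensions $uv(u+v)/2$ take $O(x^{2/3+\delta})$ values up to $x$. The Weyl module is irreducible unless $u,v<p<u+v$. In that case it has one further composition factor, which is the Weyl module with coordinates $(a,b)=(p-v,p-u)$ \cite[II.8.20]{Jan}. Put $c=u+v-p$. Then $u=a+c$, $v=b+c$, $a+b+c=p$ and
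\[
\dim L(\l)=\tfrac12uv(u+v)-\tfrac12ab(a+b)=c\left(ab+p(p+c)/2\right).
\]
If $a\ne b$, then this module is in row (c). If $a=b$, then it is determined by $p$ and $c$, and its dimension is at least $cp^2/2$. This gives at most $\sum_p\min\{p,2xp^{-2}\}\ll x^{2/3}$ dimensions.
\end{proof}

\section{Completion of the proofs}\label{s:final}

Fix a large constant $n_0$. Let $\cE$ consist of the following integers:
\begin{itemize}
\item the integers up to $n_0$, and the perfect powers;
\item the dimensions of the members of the sparse families in Theorems \ref{t:nondef} and \ref{t:def};
\item the integers $t$, $t\pm1$ and $(t\pm1)/2$, where $t$ is a prime power which is not prime.
\end{itemize}
Then $|\cE\cap[1,x]|\ll x^{5/6+\delta}$. Theorem \ref{t:main} follows from the next two propositions.

\begin{prop}\label{p:nec}
If $n\not\in\cE$ and $H\in\cS$, then $(H_0,V)$ is in Table \ref{tab:main}.
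\end{prop}

\begin{proof}
Suppose $H_0\in{\rm Lie}(p)$. Since $n$ is not a perfect power, Lemma \ref{l:tensor} allows us to assume that $V$ is restricted. It is not natural, since $H_0\not\cong G_0$. So $H_0$ has type $A_1$, or $V$ is as in row (c). In both cases $H_0$ is defined over $\mathbb{F}_q$ by \cite[Proposition 5.4.6]{KL} and Definition \ref{d:s}. In type $A_1$ we have $n\leqs p$, so row (b) holds unless $n=p=q$.

Now suppose $H_0\not\in{\rm Lie}(p)$. One possibility is that $H_0=A_d$ and $V$ is fully deleted, so $d=n+2$ if $p\mid d$, and $d=n+1$ otherwise. The other is that $H_0={\rm L}_2(t)$. The nontrivial Brauer degrees of ${\rm SL}_2(t)$ in non-defining characteristic lie in $\{t,t\pm1,(t\pm1)/2\}$ (see \cite{Bon}), so $t$ is prime.

It remains to exclude the following cases.
\begin{itemize}
\item[(1)] $H_0=A_{n+1}$ and $p\mid n+2$, where $n\equiv2\pmod 4$ if $p=2$.
\item[(2)] $H_0={\rm L}_2(t)$ with $t$ prime (possibly $t=p$), and $V$ is the fully deleted permutation module on $t+1$ points. This includes the cases with $n=t$, and $p$ is odd because $V$ is absolutely irreducible.
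\end{itemize}
Let $d=n+2$ in (1) and $d=t+1$ in (2). Then $q=p$, the group $G_0$ is orthogonal, and $H_0<A_d<G_0$ by \cite[Section 5.3]{KL}. The group $S_d$ embeds in ${\rm Aut}(G_0)$ and induces every automorphism of $H_0$. By Schur's lemma, $H_0$ has trivial centraliser in ${\rm Aut}(G_0)$. Hence $H\leqs S_d$ and $H<HA_d<G$, a contradiction.
\end{proof}

\begin{prop}\label{p:suff}
Let $n\not\in\cE$, let $(H_0,V)$ be in Table \ref{tab:main} with attached group $G_0$, and suppose $G=G_0N_G(H_0)$. Then $N_G(H_0)$ is a maximal subgroup of $G$ in $\cS$.
\end{prop}

\begin{proof}
Let $M$ be a maximal subgroup of $G$ containing $N_G(H_0)$, so $M$ is core-free. It suffices to show that $M\in\cS$ and that $M$ has socle $H_0$. Since $n>n_0$, the parameter $t$ is large in row (d). Similarly, $p$ is large in rows (b) and (c), where $n<p^3$.

\medskip

\noindent\emph{Step 1. $M$ is not geometric.}

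Absolute irreducibility excludes $\C_1$ and $\C_3$, and Definition \ref{d:s} excludes $\C_5$ and $\C_8$. As $n$ is not a perfect power, $M\not\in\C_7$. If $M\in\C_6$, then $n$ is prime and $H_0$ embeds in ${\rm Sp}_2(n)$. This is impossible, since ${\rm Sp}_2(n)$ has a unique involution.

Suppose $M\in\C_2$, so $H_0$ transitively permutes the summands in a decomposition of $V$ into $m$ subspaces, with $1<m\leqs n$. In rows (a) and (b), $H_0$ has no proper subgroup of index at most $n$.

In row (c), a Sylow $p$-subgroup $U$ of $L$ has a one-dimensional fixed space on $V$. Each $U$-orbit on the summands contributes a nonzero fixed vector, so $U$ is transitive on them. Thus $m$ is a power of $p$ and $m\leqs p^2$. But every proper subgroup of $H_0$ has index greater than $q^2$.

In row (d) we must have $m=n=t+1$. Here $V$ is self-dual, so the summands are nondegenerate $1$-spaces. Then $V$ is induced from a character $\theta$ of a Borel subgroup with $\theta^2=1$, and such a module is reducible.

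Finally, suppose $M\in\C_4$, so $\bar V=Z_1\otimes Z_2$ for nontrivial irreducible $KL$-modules $Z_i$. In rows (a) and (d), $L$ has no nontrivial module of dimension at most $\sqrt n$. In rows (b) and (c), $\bar V$ has a single Steinberg factor. By the uniqueness in Steinberg's theorem, $Z_1$ and $Z_2$ must have nontrivial factors at the same Frobenius level. So the tensor product of two nontrivial restricted modules for ${\rm SL}_2(K)$ or ${\rm SL}_3(K)$ is irreducible. But for $p>3$ the Lie algebra is simple with a nondegenerate invariant form. If $(x_i)$ and $(x^i)$ are dual bases for it, then $\sum_i x_i\otimes x^i$ is a non-scalar endomorphism of this tensor product, contrary to Schur's lemma.

\medskip

\noindent\emph{Step 2. The socle of $M$ is $H_0$.}

By Step 1, $M\in\cS$. Its socle $M_0$ contains $H_0$, and $(M_0,V)$ is in Table \ref{tab:main} by Proposition \ref{p:nec}. Suppose $H_0<M_0$.

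If $M_0$ is in row (d), then $H_0\cong A_5$, which is false. If $M_0$ is in row (b) or (c), then $H_0$ has a projective representation of degree at most $3$ in characteristic $p$. So $H_0$ is also in row (b) or (c). But the row and the sign $\e$ are determined by $G_0$, which gives $H_0\cong M_0$.

Hence $M_0=A_d$ with $d\leqs n+2$. In particular, $q=p$ and $G_0$ is symplectic or orthogonal, so $H_0$ is not in row (c).

If $H_0$ is in row (a), then $H_0=A_{n+1}$, $d=n+2$, $p=2$ and $4\mid n$. Here the group attached to $H_0$ is orthogonal, whereas the group attached to $M_0$ is symplectic \cite[Section 5.3]{KL}.

If $H_0$ is in row (b), then $n+2\leqs p+1\leqs d$. So $d=n+2=p+1$, which contradicts $p\mid d$.

If $H_0$ is in row (d), then $t+1\leqs d\leqs n+2\leqs t+3$. So $H_0$ has one nontrivial orbit on the $d$ points, and this has length $t+1$. Thus $V$ is a composition factor of the permutation module on $t+1$ points, and $n\leqs t$. It follows that $n=t-1$ and $d=t+1$, so $V$ is fully deleted. This is excluded in row (d).
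\end{proof}

This completes the proof of Theorem \ref{t:main}.

\begin{proof}[Proof of Theorem \ref{t:count}]
Fix $G$. We count the pairs $(H_0,V)$ that can arise from a subgroup in $\cS$, up to field twists.

Suppose $H_0\in{\rm Lie}(p)$ and apply Lemma \ref{l:tensor}. There are $O(\log n)$ possibilities for $m$. For each of them, \eqref{e:fixedp} gives $O(n^{2/3+\delta})$ possibilities for the root system and the restricted module underlying $V_1$. (The natural modules and the modules for $A_1$ add only $O(1)$ of a given dimension.) By \cite[Proposition 5.4.6 and Remark 5.4.7]{KL}, there are then $O(\log n)$ possibilities for the field of definition of $H_0$. So this case gives $O(n^{5/6})$ pairs.

Suppose $H_0\not\in{\rm Lie}(p)$. By (S2) in Theorem \ref{t:nondef}, there are $O(n^{5/6+\delta})$ pairs with $H_0$ not of the form ${\rm L}_2(t)$. If $H_0={\rm L}_2(t)$, then $t\in\{n,n\pm1,2n\pm1\}$. This gives $O(n)$ pairs, and all but $O(1)$ of the modules are self-dual.

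Each pair gives one ${\rm Aut}(G_0)$-class of socles, which proves the upper bound in (i). It gives at most $8$ classes in $G_0$ if $V$ is self-dual, and at most $n$ otherwise. Since $H=N_G(H_0)$, part (ii) follows.

For the lower bound, note that there are infinitely many primes $t$ with $n=t-1\not\in\cE$, because $\cE$ has $o(x/\log x)$ elements up to $x$. Choose a prime $p\equiv1\pmod{t+1}$. The group ${\rm SL}_2(t)$ has $t/4+O(1)$ faithful irreducible characters of degree $n$. They are symplectic and fixed by all automorphisms of ${\rm SL}_2(t)$. Their reductions modulo $p$ are distinct, irreducible and realisable over $\mathbb{F}_p$. By Theorem \ref{t:main}, each gives a maximal subgroup of ${\rm PSp}_n(p)$ in $\cS$, and no two of the socles are conjugate under ${\rm Aut}({\rm PSp}_n(p))$.
\end{proof}

\end{document}
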